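# Determinantal degenerations of quintic threefolds and the essential dimension of their rational curves

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $X\subset\mathbb P^4$ be the generic quintic threefold, defined over the field $K$ generated over $\mathbb C$ by its 126 coefficients. Call a smooth rational curve on $X$ *rigid* if its normal bundle is $\mathcal O(-1)^2$. The rigid curves of degree $e$ form a finite étale $K$-scheme $R_e$, which is nonempty by work of Clemens [C] and Katz [K2]. For example, $R_1$ consists of the 2875 lines. On how many parameters do these curves depend? Can a change of variables reduce the problem of finding them to an equation with fewer parameters than $X$ has moduli?

The number in question is the *essential dimension* $\operatorname{ed}(R_e)$ of Buhler and Reichstein [BR]. It is the least transcendence degree over $\mathbb C$ of a subfield to which $R_e$ descends. A general quintic has no nontrivial linear automorphisms [MM], so $R_e$ descends to the function field of the moduli space $\mathcal M$. Thus $\operatorname{ed}(R_e)\le 101$. We show that no further reduction is possible, in any degree.

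**Theorem 6.1.** *For every $e\ge1$, one has $\operatorname{ed}(R_e)=101$. The same holds after any finite extension of $K$ of odd degree.*

Harris [H] proved that the Galois group of the lines is the full symmetric group, and Hashimoto and Kadets [HK] treated other linear spaces. The group alone does not bound the essential dimension from below by more than one, since every finite group acts faithfully on a curve. Farb and Wolfson [FW] proposed measuring enumerative problems by essential dimension and resolvent degree. Maximal essential dimension has been established for many congruence covers [FKW] and for multiplication maps of abelian varieties [KZ]. We know of no earlier computation for curves on the quintic, even for $e=1$.

The proof is by degeneration. Katz [K1] and Wu [W] determined the limits of the lines when a hypersurface breaks into two components, and Wu showed that such a degeneration has no monodromy. We need as much monodromy as possible. We therefore take
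$$X_t=\{\det M+t^2G=0\},$$
where $M$ is a symmetric $5\times5$ matrix of linear forms and $G$ is a quintic. The symmetroid $X_0$ is singular along a curve $Z$ of genus 26; its geometry over $\mathbb C$ is studied in [HT]. The count $101=75+26$ comes from $G|_Z$ and the moduli of $M$.

Section 2 describes $Z$. Section 3 constructs limiting curves of every degree that meet $Z$ in at least 200 points. In section 4 we show that each such point contributes a square root to the splitting field of $R_e$. The main step, in section 5, is that 101 of the radicands have independent differentials modulo 2. The idea of bounding essential dimension by differentials in characteristic $p$ is taken from [FKW]. Section 6 concludes with the standard argument using Pfister forms and the Tsen–Lang theorem.

We neither assume nor prove Clemens' finiteness conjecture, and we obtain no lower bound for the resolvent degree.

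## 2. The quintic symmetroid and its double curve

Throughout, $k$ is an algebraically closed field of characteristic 2. Let $\mathcal S\cong\mathbb A^{75}_{\mathbb Z}$ be the space of symmetric $5\times5$ matrices of linear forms in $x_0,\dots,x_4$. For a point $M$ of $\mathcal S$, let $Z\subset\mathbb P^4$ be defined by the $4\times4$ minors, and put
$$Y=\{(x,w)\mid M(x)w=0\}\subset\mathbb P^4\times\mathbb P^4 .$$
Write $h,h'$ for the two hyperplane classes. Locally on $Y$, in a basis whose first vector is $w$, we have $M=0\oplus N$. Hence
$$\operatorname{adj}M=\eta\,ww^T\quad\text{on }Y,\tag{2.1}$$
where $\eta$ is a section of $\mathcal O_Y(4,-2)$ given locally by $\det N$. Its zero scheme is the preimage of $Z$.

**Lemma 2.2.** *Let $M\in\mathcal S(k)$ be general.*

(a) *$Z$ is a smooth, connected, nondegenerate, projectively normal curve of degree 20 and genus 26, along which $M$ has rank 3. The complete intersection $Y$ is an integral threefold.*

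(b) *Let $\mathcal K=\ker M|_Z$, $\kappa=\det\mathcal K^*$, and $L=\kappa(1)$. Then $L^2\cong\mathcal O_Z(5)$ and $L\cong\omega_Z$. These isomorphisms also hold in families, locally on the base.*

(c) *The map $H^0(\mathcal O(1))\otimes\bigwedge^2(k^5)^*\to H^0(L)$ is surjective.*

*Proof.* The symmetric matrices of corank $c$ form a smooth variety of codimension $\binom{c+1}2$. Bertini's theorem shows that $M$ has corank at most 2 everywhere, that $Z$ is a smooth curve, and that $\{\det M=0\}$ is smooth outside $Z$. The assertion about $Y$ follows.

When the submaximal minors of a symmetric matrix generate an ideal of grade 3, Józefiak [J] gives a free resolution, valid in every characteristic. Here it has the form
$$0\to\mathcal O(-6)^{10}\to\mathcal O(-5)^{24}\to\mathcal O(-4)^{15}\to\mathcal I_Z\to0 .$$
This gives the rest of (a). Dualizing shows that $h^0(\omega_Z(-1))=10$ and that these sections generate the canonical module.

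The discriminant of the nondegenerate form induced by $M$ on $\mathcal O^5/\mathcal K$ is an isomorphism $\kappa^2\cong\mathcal O_Z(3)$. The normal bundle of $Z$ is the bundle of $\mathcal O(1)$-valued symmetric forms on $\mathcal K$, and has determinant $\kappa^3(3)$. This proves (b).

For (c), it remains to see that the ten Plücker coordinates are independent in $H^0(\kappa)$. Consider $\operatorname{diag}(x_0,\dots,x_4)+sJ$, where $s=\sum x_i$ and all entries of $J$ are 1. At a general point of $x_i=x_j=s=0$, this linear system meets the corank 2 locus transversally, with kernel $\langle e_i,e_j\rangle$. These ten points persist under deformation of the matrix, and their Plücker vectors remain independent. ∎

**Theorem 2.3.** *For general $M\in\mathcal S(k)$, the Kodaira–Spencer map $T_M\mathcal S\to H^1(Z,T_Z)$ has rank at least 26.*

*Proof.* Let $\dot M$ be in the kernel. Since $\mathcal O_Z(5)\cong\omega_Z^2$ and $5\ne0$ in $k$, the induced deformation of $\mathcal O_Z(1)$ is trivial. By linear normality, the deformation of $Z\subset\mathbb P^4$ comes from a linear substitution in $x$. Such substitutions contribute a subspace of dimension at most 25 containing $M$. Modulo that subspace, $\dot M$ lies in
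$$N_0=\{\dot M\mid \dot M|_{\mathcal K\times\mathcal K}=0\},$$
which also contains $M$. If $\dim N_0\le25$, the kernel has dimension at most 49, as required.

For $\dot M\in N_0$, the section $w^T\dot Mw$ on $Y$ is divisible by $\eta$. The quotient is a section of $\mathcal O_Y(-3,4)$. It is zero, because $h'$ is nef and
$$(4h'-3h)\,h'^2\,(h+h')^5=20-30<0 .$$
The Koszul complex of $Y$ now gives $w^T\dot Mw=w^TAMw$ for a constant matrix $A$.

In characteristic 2 the left side has no terms $w_iw_j$ with $i\ne j$, so $AM$ is symmetric. For general $M$ this forces $A$ to be a scalar $\lambda$. Indeed, it does so when the coefficients of $M$ include the identity, a diagonal matrix with distinct entries, and $J$. Thus $\dot M-\lambda M$ is alternating. It lies in the kernel of the map in Lemma 2.2(c), which has dimension $50-26=24$. ∎

## 3. Rational curves of every degree on the symmetroid

Call a smooth rational curve $C\subset Y$ *admissible of degree $e$* if:

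1. the first projection embeds $C$ as a curve of degree $e$, and $h'\cdot C=e-1$;
2. $Y$ is a smooth threefold along $C$, and $N_{C/Y}=\mathcal O(-1)^2$;
3. $\eta|_C$ has $2e+2$ simple zeros.

The images of these zeros in $Z$ are the *contact points* of $C$. The matrix $M$ has rank 3 at each of them. The conditions are open, and $N_{C/Y}$ has no cohomology. Hence the scheme of admissible curves with a marked contact point is étale over $\mathcal S$.

**Theorem 3.1.** *Fix $e\ge1$. For general $M\in\mathcal S(k)$, the admissible curves of degree $e$ have at least 200 distinct contact points in total.*

*Proof for $e=1$.* The pairs $(\ell,w)$ with $M(x)w=0$ for all $x\in\ell$ are the zeros of a section of $(U^*\boxtimes\mathcal O(1))^5$ on $G(2,5)\times\mathbb P^4$, where $U$ is the universal subbundle. The top Chern class is
$$(h'^2+\sigma_1h'+\sigma_{1,1})^5=h'^4\,(10\sigma_{1,1}^3+30\sigma_1^2\sigma_{1,1}^2+5\sigma_1^4\sigma_{1,1}),$$
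of degree $10+30+10=50$.

The variety of triples $(M,\ell,w)$ is irreducible of dimension 75. So one admissible example shows that a general $M$ has 50 admissible lines. Take
$$M=\begin{pmatrix}x_2&f^T\\ f&\operatorname{diag}(x_1-c_ix_0)\end{pmatrix},\qquad f=(x_3,x_3,x_4,x_4)^T,$$
with $c_1,\dots,c_4$ distinct, $\ell=\{x_2=x_3=x_4=0\}$, and $w=e_0$. The linearized equations are a map $H^0(\mathcal O(1)^3\oplus\mathcal O^4)\to H^0(\mathcal O(1)^5)$. It is bijective, because a linear form on $\ell$ with two zeros vanishes. This gives condition 2, and $\eta|_\ell=\prod(x_1-c_ix_0)$ gives condition 3.

The 50 lines are disjoint. Two meeting lines with different vectors $w$ depend on 18 parameters and impose $9+5+5=19$ conditions on $M$. With the same $w$, they depend on 14 parameters and impose 15 conditions. We therefore obtain 200 contact points. ∎

For $e\ge2$, it is enough by étaleness to find one suitable $M$ over an extension of $k$. We choose it so that $Y$ contains a rational surface with many exceptional curves.

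Let $Q_j$ be the space of binary forms of degree $j$, written as polynomials in $z$. Identify the first $\mathbb P^4$ with the space of linear functionals $x$ on $Q_4$, up to scale. Let $A(x)$ be the symmetric form $(q,q')\mapsto x(qq')$ on $Q_2$. Let $B:Q_2\to Q_4$ be the generic linear map, and work over the algebraic closure of its field of coefficients. Put $b(x)q=x(Bq)$ and
$$S=\{(x,q)\mid A(x)q=0,\ b(x)q=0\}\subset\mathbb P^4\times\mathbb P^2 .$$

**Lemma 3.2.** *The surface $S$ is the blow-up of $\mathbb P^2$ at ten points, whose Galois group contains $\mathfrak A_{10}$. The first projection embeds $S$, and $-K_S=h-h'$. Some member of $|-2K_S|$ has irreducible support.*

*Proof.* Let $\mathcal V$ be the rank 2 bundle on $\mathbb P^2$ with fibers $Q_4/qQ_2$. The sections $B$ generate the 1-jets of $\mathcal V(1)$, and $c_2(\mathcal V(1))=10$. So $B$ has ten simple zeros, none of them a square, and $S$ is their blow-up.

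For $q=(z-s)(z-t)$, put $\varphi(s,t)=(Bq)(s)$. The map $B\mapsto\varphi$ is onto the forms of bidegree $(5,1)$, so $\Gamma=\{\varphi=0\}$ is a smooth rational curve. For $s\ne t$, the form $q$ is a zero of the section exactly when $(s,t)$ and $(t,s)$ lie on $\Gamma$.

Since $\mathcal O(5,1)$ has degree 10 on $\Gamma$, any eight points of $\Gamma$ impose independent conditions. The variety of maps $B$ with four ordered distinct zeros is therefore, over a dense open set of $B$'s, open in a vector bundle over an open subset of $(\mathbb P^2)^4$. Thus the Galois group is 4-transitive. It contains a 7-cycle, hence contains $\mathfrak A_{10}$ by Jordan's theorem.

The Hankel form $A(x)$ has rank at most 1 only when $x$ is evaluation at some $s$. In that case $b(x)$ is nonzero on $\ker A(x)$, since $\varphi(s,\cdot)\ne0$. So the nonempty fibers of $S\to\mathbb P^4$, which are linear spaces, are reduced points.

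Adjunction gives $K_S=h'-h$. As in (2.1), $\operatorname{adj}A=\eta_0\,qq^T$ on $S$, where $\eta_0$ is a section of $-2K_S$. Its zero set is the locus where $A(x)$ has rank 1, which is an image of $\Gamma$. ∎

**Lemma 3.3.** *For every $e\ge2$, the surface $S$ contains at least 45 smooth rational $(-1)$-curves with $h\cdot C=e$ and $h'\cdot C=e-1$.*

*Proof.* Let $E_1,\dots,E_{10}$ be the exceptional curves, and let $S'$ be obtained by contracting $E_{10}$. Write $K'$ for its canonical class. Since $K'^2=0$, Lemma 3.2 shows that $-K'$ is nef.

There are no $(-2)$-curves on $S'$. Such a curve gives a root in the negative definite lattice $K'^\perp/K'$ of type $E_8$, and its $\mathfrak A_9$-orbit has 72 or 84 elements. Distinct conjugate curves intersect nonnegatively. But a negative definite space of dimension 8 contains at most 16 nonzero vectors with pairwise nonnegative products.

It follows that every class $C$ on $S'$ with $C^2=C\cdot K'=-1$ and $C\cdot h'\ge0$ is a $(-1)$-curve. It is effective by Riemann–Roch. Exactly one component $C'$ has $-K'\cdot C'=1$, and the others are multiples of $-K'$. Hence $C'=C+aK'$ with $a\ge0$. Adjunction gives $-1-2a=C'^2\ge-1$, so $a=0$.

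Write $e-1=3j+\rho$ with $0\le\rho\le2$. According to the value of $\rho$, put
$$C_0=E_5,\qquad h'-E_5-E_6,\qquad\text{or}\qquad 2h'-E_1-\dots-E_5 .$$
Choose
$$\alpha=\sum_{i=1}^4a_iE_i+a(E_8-E_9),\qquad \sum a_i=0,\qquad \alpha^2=-2j .$$
This is possible because the root lattice $A_3\cong D_3$ represents every even sum of three squares, and one of $2j$, $2j-2$ is such a sum. Then $C=C_0+\alpha-jK'$ is a $(-1)$-curve on $S'$ with $h'\cdot C=e-1$.

Two of its coefficients at $E_5,E_6,E_7$ are equal, and the third differs from them by one. Suppose $C$ passes through the tenth point. Then its strict transform $R$ is an irreducible $(-2)$-curve, and the 3-cycle $\sigma=(5\,6\,7)$ gives $R\cdot\sigma R=-1$. This is impossible. So $C$ is a $(-1)$-curve on $S$, and $h\cdot C=e$.

No nine of its ten exceptional coefficients are equal. Otherwise $C=(e-1)h'-mE_i$, and $C^2=-1$ would force $e=1$. Its $\mathfrak A_{10}$-orbit therefore has at least 45 elements. ∎

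*Proof of Theorem 3.1 for $e\ge2$.* For general linear forms $l_1,l_2,l_3$, take
$$M=\begin{pmatrix}A&b^T&0\\ b&l_1&l_2\\ 0&l_2&l_3\end{pmatrix},\qquad w=(q,w_3,w_4).$$
Then $S=Y\cap\{w_3=w_4=0\}$. Along $S$, the scheme $Y$ is a smooth threefold except where $l_2=l_3=0$, and this locus misses our 45 curves. Since $\omega_Y$ is trivial, the normal bundle of each curve is an extension of $\mathcal O(-1)$ by $\mathcal O(-1)$.

Expanding the determinant gives
$$\eta|_S=l_3(l_1\eta_0+\eta_1)-l_2^2\eta_0,$$
with $\eta_1$ independent of the $l_i$. The sections $\eta_0,\eta_1$ have no common zero, because $b(x)$ is nonzero on $\ker A(x)$ when $A(x)$ has rank 1. Thus the linear systems $\langle x_i\rangle$ and $\langle x_i\eta_0,\eta_1\rangle$ are both base point free and birational on the union of the 45 curves. For $l_2=0$ and general $l_1,l_3$, the section $\eta$ therefore has only simple zeros on that union, all at smooth points. The same holds for general $l_2$. We get $45(2e+2)>200$ distinct contact points. ∎

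## 4. The monodromy of the limiting curves

Let $\Omega\supset\mathbb C$ be a field, and let $M\in\mathcal S(\Omega)$. If $M(p)$ has rank 3, let $\Delta(p)$ be the discriminant of its nondegenerate quotient. For a quintic $G$ with $G(p)\ne0$, put
$$u(p)=G(p)/\Delta(p).$$
Modulo squares, this is independent of the choices. In the notation of Lemma 2.2, it is the value of $G\in H^0(L^2)$ in the square of a frame of $L$.

**Theorem 4.1.** *Let $C$ be an admissible curve over $\Omega$ whose contact points $p_1,\dots,p_r$ are rational. Let $G$ be a quintic over $\Omega$ vanishing at none of them. Then $C$ is the limit of $2^r$ smooth rational curves on $\{\det M+t^2G=0\}$, each a reduced isolated point of the Hilbert scheme. Their field of definition over $\Omega((t))$ contains every $\sqrt{u(p_i)}$.*

*Proof.* The Hilbert scheme $\mathcal H$ of smooth rational curves of degree $e$ in $\mathbb P^4$ is smooth of dimension $5e+1$. The form $\det M$ induces a section $s$ of the bundle of rank $5e+1$ with fiber $H^0(\mathcal O_C(5))$. We compute the first two derivatives of $s$ at $C$.

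By admissibility, the map
$$H^0(N_{C/\mathbb P^4\times\mathbb P^4})\to H^0(\mathcal O_C(1,1))^5,\qquad(\dot x,\dot w)\mapsto y=M(\dot x)w+M(x)\dot w$$
is bijective. By (2.1),
$$ds(\dot x)=\eta\,w^TM(\dot x)w=\eta\,w^Ty .$$
Write $\ker M(p_i)=\langle w(p_i),v_i\rangle$. The number
$$y_i=v_i^Ty(p_i)=v_i^TM(\dot x(p_i))\,w(p_i)$$
depends only on $\dot x$.

The map of sheaves $y\mapsto(w^Ty,y_1,\dots,y_r)$ is surjective. Its kernel contains, with torsion quotient, the globally generated sheaf $M\cdot\mathcal O_C(0,1)^5$. So the kernel has no $H^1$, and the map is surjective on sections. Consequently, the image of $ds$ consists of all sections vanishing at $p_1,\dots,p_r$, and $y_1,\dots,y_r$ are coordinates on $\ker ds$.

Near $p_i$, a Schur complement gives $\det M=\Delta\cdot(ab-c^2)$. Here $a,b,c$ vanish at $p_i$, where $da=w^TM(\cdot)w$ and $dc=v_i^TM(\cdot)w$. For $\dot x\in\ker ds$, we have $da(\dot x)=0$. The quadratic term of $s$ on $\ker ds$, evaluated at $p_i$, is therefore $-\Delta(p_i)y_i^2$.

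Extend the $y_i$ to local coordinates on $\mathcal H$, and eliminate the other coordinates by the formal implicit function theorem. The equations for a curve to lie on $\det M+t^2G=0$ become
$$\Delta(p_i)y_i^2=t^2G(p_i)+(\text{terms of order}\ge3\text{ in }y_1,\dots,y_r,t),\qquad 1\le i\le r .$$
Substitute $y_i=tz_i$ and apply Hensel's lemma. We obtain $2^r$ simple solutions
$$y_i=\pm t\sqrt{u(p_i)}+O(t^2)$$
over $\Omega_1[[t]]$, where $\Omega_1$ is generated by these square roots. Every nontrivial element of $\operatorname{Gal}(\Omega_1/\Omega)$ moves them. ∎

**Example.** Each of the 50 admissible lines absorbs 16 lines. Together they account for 800 of the 2875.

## 5. An independence theorem in characteristic two

**Theorem 5.1.** *Let $U\to\mathcal S_k$ be étale, with $U$ irreducible, and let $p_1,\dots,p_{200}$ be disjoint sections of the family of curves $Z$ over $U$. Regard the $u(p_i)$ as rational functions on $U\times H^0(\mathbb P^4,\mathcal O(5))$. Then their differentials span a space of dimension at least 101.*

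Fix a general point of $U$, with curve $Z$, and put $P=\sum p_i$ and $\omega=\omega_Z$. In characteristic 2, the square of a line bundle has a canonical connection, for which squares of local frames are horizontal. Thus we have a linear map
$$d:H^0(L^2)\to H^0(L^2\otimes\omega)=H^0(\omega^3).$$
Its kernel consists of the squares of sections of $L$. Its image $V$ therefore has dimension $75-26=49$. Locally, $dG$ is a square times $dz$. Hence every nonzero element of $V$ has an even divisor, and the ratio of any two is a square.

The theorem will follow from the next statement.

**Proposition 5.2.** *Let $T\subset H^1(T_Z(-P))$ be a subspace of dimension 26. There is $\phi\in V$ such that multiplication by $\phi$ maps $T$ injectively to $H^1(L^2(-P))$.*

Put
$$\mathcal A=\omega^2(P),\qquad\mathcal B=\omega^{-1}(P),\qquad\mathcal C=\omega^5(-P),$$
of degrees 300, 150, and 50. By Serre duality, a class $\theta\in H^1(T_Z(-P))$ is a functional on $H^0(\mathcal A)$. Moreover, $\theta\phi=0$ exactly when $\theta$ annihilates $\phi H^0(\mathcal B)$.

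Call a space of sections of a line bundle *inseparable* if all ratios of its nonzero elements are squares. A general double point imposes two conditions on any space which is not inseparable, and at least one on any nonzero space. Taking square roots, we see that an inseparable subspace of $H^0(\mathcal A)$ has dimension at most 151. By Clifford's theorem in degree at most 25, an inseparable subspace of $H^0(\mathcal C)$ has dimension at most 13.

**Lemma 5.3.** *Let $W\subset V$ have dimension $m\ge24$ and base divisor $2D$. If $\theta W=0$, then $\theta$ annihilates $H^0(\mathcal A(-2D))$.*

*Proof.* Impose vanishing at general points, one at a time, to get
$$W=W_m\supset W_{m-1}\supset\dots\supset W_1,\qquad\dim W_i=i .$$
Let $2D_i$ be the base divisor of $W_i$, and put $J_i=D_i-D_{i+1}$. We claim that
$$H^1(\mathcal B(-2J_i))=0\qquad(1\le i<m).\tag{5.4}$$

Otherwise, multiplication by a nonzero section of $\omega\otimes\mathcal B^{-1}(2J_i)$ embeds $W_i$ as an inseparable subspace of $H^0(\mathcal C(-2D_{i+1}))$. In particular, $i\le13$. Now $D_{i+1}$ contains at least $23-i$ general points. Since $h^0(\mathcal C)\le26$, doubling the first seven of them leaves a space of dimension at most 13. The next $16-i$ points reduce this to at most $\max(0,i-3)<i$. This proves (5.4).

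The functional $\theta$ annihilates $H^0(\mathcal A(-2D_1))=W_1H^0(\mathcal B)$. A general $\phi\in W_{i+1}$ generates $\omega^3(-2D_{i+1})$ along $J_i$. So (5.4) gives
$$H^0(\mathcal A(-2D_{i+1}))=H^0(\mathcal A(-2D_i))+\phi H^0(\mathcal B).$$
The lemma follows by induction on $i$. ∎

**Lemma 5.5.** *Let $1\le j\le26$, and let $\Xi\subset\operatorname{Sym}^jZ$ be a proper closed subset. Then a general $\phi\in V$ vanishes on no divisor $2D$ with $D\in\Xi$. For general $D$ of degree $j$, vanishing on $2D$ imposes $j$ conditions on $V$.*

*Proof.* The vanishing of $dG$ on $2D$ means that the $j$ odd Taylor coefficients of $G|_{2D}$ vanish. These conditions are independent if $H^1(\omega^2(-2D))=0$, which always holds for $j\le24$.

For $j=25$ or $26$, an exceptional $D$ has $\mathcal O(2D)\cong\omega(D')$, with $D'$ effective of degree at most 2. The corresponding classes $\mathcal O(D)$ form a set of dimension at most 2, and $\dim|D|\le13$ by Clifford's theorem. So the exceptional divisors form a set of dimension at most 15, and each imposes at least 24 conditions. The other members of $\Xi$ form a set of dimension less than $j$, and each imposes $j$ conditions. In both cases the corresponding subspaces cannot fill out a dense subset of $V$. ∎

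*Proof of Proposition 5.2.* The annihilator $T^\perp\subset H^0(\mathcal A)$ has dimension $275-26=249$. Since $249-48>151$, up to 25 general double points impose independent conditions on it. Thus
$$T^\perp+H^0(\mathcal A(-2D))=H^0(\mathcal A)\tag{5.6}$$
for a general effective divisor $D$ of any degree at most 25.

Suppose the proposition is false. Then a component of
$$\{([\theta],\phi)\in\mathbb P(T)\times V\mid\theta\phi=0\}$$
dominates $V$. Its nonempty fibers over $\mathbb P(T)=\mathbb P^{25}$ have dimension at least 24. Hence a general $\phi$ lies in a subspace $W\subset V$ with $\dim W\ge24$ and $\theta W=0$, for some nonzero $\theta\in T$.

Let $2D$ be the base divisor of $W$. By Lemma 5.5, a subdivisor of $D$ of degree 26 would give $\dim W\le23$. So $\deg D\le25$. By Lemma 5.5 again, (5.6) holds for $D$. Lemma 5.3 now gives $\theta=0$, a contradiction. ∎

*Proof of Theorem 5.1.* At a point with quintic $G$, the differential of $(u(p_1),\dots,u(p_{200}))$ takes values in $H^0(L^2|_P)$. The variations of $G$ alone give the subspace $H^0(L^2)$. It has dimension 75, since $\deg P>\deg L^2$. The quotient by this subspace is $H^1(L^2(-P))$.

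Let $\zeta$ be a tangent vector to $U$. Choose local lifts $\partial_\alpha$ of $\zeta$ along $Z$ that are tangent to the sections $p_i$. The cocycle $\partial_\alpha-\partial_\beta$ is the Kodaira–Spencer class $\theta(\zeta)\in H^1(T_Z(-P))$ of the pointed curve. Using the canonical connection on the total space, the local sections $\partial_\alpha G$ of $L^2$ take the values $du(p_i)(\zeta)$ on $P$. Therefore the image of $\zeta$ in $H^1(L^2(-P))$ is $\theta(\zeta)\,dG$.

By Theorem 2.3, the image of $\theta$ contains a subspace $T$ of dimension 26. Choose $G$ so that $dG$ is as in Proposition 5.2. The differential then has rank at least $75+26$ at this point, and hence generically. ∎

## 6. The essential dimension is 101

**Theorem 6.1.** *For every $e\ge1$, one has $\operatorname{ed}(R_e)=101$. The same holds after any finite extension of $K$ of odd degree.*

*Proof.* The upper bound was noted in the introduction. Extend the 2-adic valuation to $\mathbb C$, and let $k$ be its residue field. Let $M$ and $G$ have independent indeterminate coefficients. Give $\mathbb C(M,G)$ the Gauss valuation, and let $\Omega$ be the fraction field of a strict henselization. The residue field $\overline\Omega$ is a separable closure of $k(M,G)$.

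By Theorem 3.1 and étaleness, there are admissible curves of degree $e$ over $\Omega$, all of whose contact points are rational, such that 200 of these points have distinct reductions. We may represent the corresponding classes $u(p)$ by units. By Theorem 5.1, we can select $u_1,\dots,u_{101}$ among them whose residues have linearly independent differentials. Equivalently, the products $\prod_{i\in I}\bar u_i$ are linearly independent over $\overline\Omega^{\,2}$.

It follows that the Pfister form
$$\Phi=\sum_{I\subset\{1,\dots,101\}}\Big(\prod_{i\in I}u_i\Big)z_I^2$$
is anisotropic over $\Omega$. Indeed, a nontrivial zero could be scaled to be integral with one coordinate a unit, and its reduction would contradict this independence. Taking leading terms shows that $\Phi$ is also anisotropic over $\Omega((t))$.

The coefficients of $\det M+t^2G$ are algebraically independent over $\mathbb C$, so they define an embedding $K\subset\Omega((t))$. By Theorem 4.1, the splitting field of $R_e$ over $\Omega((t))$ contains every $\sqrt{u_i}$.

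Let $K'/K$ have odd degree. Some factor $\Omega'$ of $K'\otimes_K\Omega((t))$ has odd degree over $\Omega((t))$. By Springer's theorem, $\Phi$ remains anisotropic over $\Omega'$.

Suppose that $R_e\otimes K'$ descends to a field $K_0$ of transcendence degree at most 100 over $\mathbb C$. Replace $K_0$ by its algebraic closure in $\Omega'$. The splitting fields over $K_0$ and over $\Omega'$ then have the same Galois group. Hence every $u_i$ lies in $K_0$ modulo squares of $\Omega'$, and $\Phi$ is defined over $K_0$. By the Tsen–Lang theorem [L], every quadratic form over $K_0$ in more than $2^{100}$ variables is isotropic. This is a contradiction. ∎

**Corollary 6.2.** *Let $\mathcal M\dashrightarrow B$ be a dominant rational map whose general fiber is irreducible of positive dimension. For every $e$, the monodromy group of the rigid curves of degree $e$ along a general fiber has even order. In particular, it is nontrivial.*

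*Proof.* This group is a normal subgroup $N$ of the Galois group $\Pi$ over $\mathbb C(\mathcal M)$, and $\Pi/N$ is the group of an extension of $\mathbb C(B)$. If $N$ has odd order, a Sylow 2-subgroup of $\Pi$ embeds in $\Pi/N$. Its fixed field has odd degree, and over that field the cover descends to a finite extension of $\mathbb C(B)$. Since $\dim B\le100$, this contradicts Theorem 6.1. ∎

**Question.** Do the lines on the generic hypersurface of degree $2n-3$ in $\mathbb P^n$ have essential dimension equal to the number of moduli for all $n\ge5$? The symmetroid is still available, but its singular locus has dimension $n-3$, and the argument of section 5 applies only to curves.
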